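\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the noise-induced modulational instability for the focusing nonlinear Schr\"odinger equation and its asymptotic energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger (NLS) equation on a long circle, with an initial datum equal to a smooth periodic wave plus weak Gaussian noise. We prove that the kinetic and potential energies, averaged over time and over the noise, converge to limits determined by a Dirichlet problem outside the Lax spectrum of the wave. For the plane wave the fourth moment doubles. For every dnoidal wave the ratio of potential to kinetic energy tends to $-2$. These two laws were observed numerically by Agafontsev and Zakharov. The main tool is a two-fold Darboux-B\"acklund transformation built from Bloch solutions. It almost preserves the law of the noise, while its Cauchy-type determinant detects any near-collision of the two Bloch solutions at a later time.
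\end{abstract}

\section{Introduction}
This paper concerns the long-time statistics of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
\ii\psi_t+\psi_{xx}+2|\psi|^2\psi=0 .
\end{equation}
We write $\av{f}$ for the spatial mean of a periodic function $f$. The kinetic and potential energies are $\av{|\psi_x|^2}$ and $-\av{|\psi|^4}$, and only their sum is conserved.

Equation \eqref{NLS} is integrable \cite{ZS}, and its plane waves and elliptic waves are modulationally unstable. Weak noise turns them into a disordered field, a basic example of what Zakharov called integrable turbulence \cite{Z}. In large simulations, Agafontsev and Zakharov \cite{AZ1} found that for the plane wave of amplitude one the ensemble average of $|\psi|^4$ passes from $1$ to $2$. For dnoidal waves they found that the ratio of potential to kinetic energy tends to $-2$, whatever the elliptic modulus \cite{AZ2}. The plane wave problem has also been studied in optical fiber experiments \cite{Kraych}.

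The accepted explanation models the final state by a soliton gas. Gelash et al.\ \cite{Gelash} reproduced the statistics numerically with random bound states of solitons. El and Tovbis \cite{ET} identified this gas as a soliton condensate, and Kuijlaars and Tovbis \cite{KT} solved its integral equations by potential theory. Congy et al.\ \cite{Congy} computed the fourth moment within this model and obtained the value $2$. These works do not show that the solution of the Cauchy problem follows the model.

The analytical results on the Cauchy problem cover other regimes. Biondini and Mantzavinos \cite{BM} treated localized perturbations of the plane wave. Grinevich and Santini \cite{GS} described the leading-order recurrence for a fixed number of unstable modes. Limit theorems are known for random multi-solitons on compact space-time sets \cite{GGMN}, and a hydrodynamic limit was recently proved for the Toda lattice \cite{AN}. To our knowledge, neither law of Agafontsev and Zakharov has been proved.

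We prove both laws for time averages, and we find their form for an arbitrary periodic wave. Let $u$ be smooth and $\ell$-periodic, and put
\[
M=\av{|u|^2},\qquad \cE=\av{|u_x|^2-|u|^4}.
\]
On the circle of length $L\in\ell\mathbb N$ we solve \eqref{NLS} with the datum
\begin{equation}\label{data}
\psi_0=u+\varepsilon v,\qquad v(x)=L^{-1/2}\sum_{k\in 2\pi\mathbb Z/L}c(k)\,\xi_k\,e^{\ii kx}.
\end{equation}
The $\xi_k$ are independent standard complex Gaussian variables, and $c(k)(1+k^2)^{s/2}$ lies between two positive constants, for a fixed integer $s\ge13$. All limits are taken along an arbitrary sequence $(L,\varepsilon,T)$ such that
\begin{equation}\label{regime}
L\to\infty,\qquad \varepsilon^2\log L\to0,\qquad \frac{\log^6(L/\varepsilon)}{T}\to0,\qquad \frac TL\to0 .
\end{equation}
Thus the noise is uniformly small, the instability has time to develop, and the circle is long compared with the time. An example is $\varepsilon=1/\log L$, $T=\sqrt L$. Our main result, Theorem \ref{thm:main}, states that
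\begin{equation}\label{main-intro}
\frac1T\int_0^T\E\av{|\psi|^4}\,dt\longrightarrow-2\cE+\frac1\pi\int_{\cO}|\nabla h|^2 .
\end{equation}
Here $\cO$ is the complement of the Lax spectrum of $u$ in the upper half-plane, and $h$ is the bounded harmonic function in $\cO$ with boundary values $\Im(2z^2)$. For plane and dnoidal waves $h=0$, and the two laws follow.

Our first ingredient has a counterpart in the asymptotic analysis of Ling and Tang \cite{LT} for the derivative NLS equation; see \cite{FLT} for its NLS predecessor. They apply the Darboux-B\"acklund transformation to an elliptic background. When every seed function reduces to a single Bloch solution, the Darboux determinant becomes a Cauchy determinant and the transformation merely shifts the background. We likewise use Bloch seeds, with the random solution itself as the background. Two Bloch solutions at nearby spectral points give a shift so small that it hardly changes the law of the datum. However, the determinant at time $T$ is large whenever the two Bloch solutions are almost parallel at that time. Comparing these facts shows that such a near-collision is improbable. The estimate is in the spirit of Wegner's \cite{W}, and it needs no invariant measure.

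The second ingredient is a comparison of two data that differ only far from the point of observation. It shows that the temporal growth rate of the Bloch solutions vanishes on the spectrum of $u$. Here we borrow from Kotani's use of non-determinism \cite{K} and from Bennewitz's proof of the local Borg-Marchenko theorem \cite{B}.

Section 2 presents the Darboux-B\"acklund transformation and its determinant. Section 3 describes the Bloch solutions for the perturbed background, and Section 4 bounds the angle between them at time $T$. Section 5 finds their growth rates. Section 6 proves \eqref{main-intro}, and Section 7 evaluates it for plane and elliptic waves. A lemma on Gaussian measures is proved in Appendix A.

\section{The Darboux-B\"acklund transformation and its determinant}
In this section $\psi$ is a classical solution of \eqref{NLS}. We write $z=\alpha+\ii\beta$ with $\beta\ge0$, and we use $^*$ and $^\dagger$ for complex and Hermitian conjugation. The Lax pair is
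\begin{equation}\label{Lax}
\Phi_x=\mathbf U\Phi,\quad \Phi_t=\mathbf V\Phi,\qquad
\mathbf U=-\ii z\sigma_3+\mathbf Q,\quad \mathbf V=2z\mathbf U+\ii\sigma_3(\mathbf Q_x-\mathbf Q^2),
\end{equation}
where $\sigma_3=\mathrm{diag}(1,-1)$ and $\mathbf Q=\left(\begin{smallmatrix}0&\psi\\-\psi^*&0\end{smallmatrix}\right)$. The Hermitian parts of $\mathbf U$ and $\mathbf V$ are $\beta\sigma_3$ and $4\alpha\beta\sigma_3+2\ii\beta\mathbf Q$. For a nonzero vector solution $\Phi$, put
\[
n=\frac{|\Phi_1|^2-|\Phi_2|^2}{\|\Phi\|^2},\qquad w=\frac{2\Phi_1^*\Phi_2}{\|\Phi\|^2},
\]
so that $n^2+|w|^2=1$. Then \eqref{Lax} gives
\begin{equation}\label{growth}
\partial_x\log\|\Phi\|=\beta n,\quad
(\partial_t-4\alpha\partial_x)\log\|\Phi\|=-2\beta\,\Im(\psi w),\quad
n_x=2\beta|w|^2+2\Re(\psi w).
\end{equation}
Let $\Psi(x;z)$ be the matrix that carries $\Phi(x,0)$ to $\Phi(x,T)$. It is entire in $z$, has determinant one, and satisfies
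\begin{equation}\label{Psi}
0\le\log\|\Psi(x;z)\|\le4|\alpha|\beta T+2\beta\int_0^T|\psi(x,t)|\,dt .
\end{equation}
The local conservation of mass and momentum yields
\begin{equation}\label{virial}
(|\psi|^2)_{tt}=J[\psi]_{xx},\qquad J[\psi]=4|\psi_x|^2-2|\psi|^4-(|\psi|^2)_{xx}.
\end{equation}

We recall the one-fold Darboux-B\"acklund transformation \cite{MS}. Let $\varphi\ne0$ solve \eqref{Lax} at $z$, with $\beta>0$, and let $\mathbf p$ be the orthogonal projection onto $\varphi$. Then $\tilde\psi=\psi+4\beta\mathbf p_{12}$ solves \eqref{NLS}. For $\zeta\neq z^*$, the matrix
\[
\mathbf D(\zeta)=\mathbb I+\big(B(\zeta)-1\big)\mathbf p,\qquad B(\zeta)=\frac{\zeta-z}{\zeta-z^*},
\]
maps solutions of the Lax pair of $\psi$ at $\zeta$ to solutions of the Lax pair of $\tilde\psi$ at $\zeta$. The next proposition is the familiar rule for the tau function.

\begin{prop}\label{prop:one}
We have $J[\tilde\psi]-J[\psi]=\partial_t^2\log\|\varphi\|^2$.
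\end{prop}
\begin{proof}
Since $\tilde\psi=\psi+2\beta w^*$, formulas \eqref{growth} give $|\tilde\psi|^2-|\psi|^2=\partial_x^2\log\|\varphi\|^2$. By \eqref{virial}, the difference of the two sides of the claim is affine in $x$. After using \eqref{NLS} and \eqref{Lax}, this difference is a polynomial in $n,w,w^*$ and finitely many $x$-derivatives of $\psi,\psi^*$. To evaluate it at a point, we may therefore assume that $\psi$ is smooth and compactly supported at the time considered. Then $w\to0$ as $|x|\to\infty$. The polynomial vanishes when $\psi\equiv0$ and $w=0$, so the affine function is zero.
\end{proof}

Now let $\psi$ be $L$-periodic. Its Lax spectrum is the set of $z$ for which the monodromy matrix of $\Phi_x=\mathbf U\Phi$ has eigenvalues of modulus one. This set contains $\R$ and does not depend on $t$. Outside it, \eqref{Lax} has two Bloch solutions
\[
\Phi_\pm(x+L,t;z)=\mu^{\pm1}\Phi_\pm(x,t;z),\qquad|\mu|>1,
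\]
which can be chosen locally holomorphic in $z$. Let $\Pi(x,t;z)$ be the projection onto $\Phi_+$ along $\Phi_-$. The angle between the two solutions is measured by
\begin{equation}\label{G}
G=\log\|\Pi\|=\log\frac{\|\Phi_+\|\,\|\Phi_-\|}{|\det(\Phi_+,\Phi_-)|},\qquad e^{2G}=1+\|\Pi-\Pi^\dagger\|^2 .
\end{equation}
The function $G$ is nonnegative and subharmonic in $z$. The functions $n_\pm,w_\pm$ associated with $\Phi_\pm$ are periodic. Averaging the last formula in \eqref{growth} gives $\beta\av{|w_\pm|^2}=-\Re\av{\psi w_\pm}$, and the Cauchy-Schwarz inequality then gives
\begin{equation}\label{psiw}
\beta\av{|\psi w_\pm|}\le\av{|\psi|^2}.
\end{equation}

Take two points $z_1=z$ and $z_2=z'=\alpha'+\ii\beta'$ outside the spectrum, with the seeds $\varphi_1=\Phi_+(z)$ and $\varphi_2=\Phi_-(z')$. We transform first with $\varphi_1$ and then with $\mathbf D(z')\varphi_2$. The result is the $L$-periodic solution
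\begin{equation}\label{twofold}
\hat\psi=\psi+4\beta\mathbf p_{12}+4\beta'\mathbf p'_{12},\qquad
\mathbf p=\frac{\Pi(z)\Pi(z)^\dagger}{\tr\Pi(z)\Pi(z)^\dagger},\quad
\mathbf p'=\frac{\mathbf A\mathbf A^\dagger}{\tr\mathbf A\mathbf A^\dagger},
\end{equation}
where $\mathbf A=\mathbf D(z')(\mathbb I-\Pi(z'))$. If $z'=z$, then $\mathbf A=\mathbf p'=\mathbb I-\mathbf p$ and $\hat\psi=\psi$. The associated Darboux determinant is
\[
\tau=4\beta\beta'\det\left(\frac{\varphi_j^\dagger\varphi_i}{\ii(z_j^*-z_i)}\right)_{1\le i,j\le2}.
\]

\begin{prop}[The two-fold determinant]\label{prop:two}
We have $J[\hat\psi]-J[\psi]=\partial_t^2\log\tau$. Suppose that $\Phi_-(z')$ is holomorphic and nonzero for $|z'-z|\le\delta<\beta$, and that $\det(\Phi_+(z),\Phi_-(z))=1$. Then at every $(x,t)$,
\begin{equation}\label{gain}
\frac1{2\pi}\int_0^{2\pi}\log\tau\big|_{z'=z+\delta e^{\ii\phi}}\,d\phi\ \ge\ 2\Big(G(x,t;z)-\log\frac{3\beta}\delta\Big)_+ .
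\end{equation}
\end{prop}
\begin{proof}
The $2\times2$ Cauchy determinant formula reads $1-4\beta\beta'/|z'-z^*|^2=|B(z')|^2$. Together with $\|\varphi_1\|^2\|\varphi_2\|^2=|\varphi_1^\dagger\varphi_2|^2+|\det(\varphi_1,\varphi_2)|^2$, it gives
\[
\tau=|\det(\varphi_1,\varphi_2)|^2+|B(z')|^2|\varphi_1^\dagger\varphi_2|^2=\|\varphi_1\|^2\|\mathbf D(z')\varphi_2\|^2 .
\]
The first claim follows by using Proposition \ref{prop:one} twice. The same formula shows that
\[
\tau\ge|\det(\varphi_1,\varphi_2)|^2\quad\text{and}\quad\tau\ge|B(z')|^2\|\varphi_1\|^2\|\varphi_2\|^2 .
\]
On the circle, $|B(z')|\ge\delta/(3\beta)$. Both $\log|\det(\varphi_1,\varphi_2)|$ and $\log\|\varphi_2\|$ are subharmonic in $z'$, so their circle means are at least their values at $z'=z$. This proves \eqref{gain}.
\end{proof}

\section{The Bloch solutions for the perturbed background}
In this section we collect estimates that are uniform in the period $L$.

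\subsection{Exponential dichotomies}
We say that a bounded matrix function $\mathbf U$ on $\R$ has a dichotomy $(D,\lambda)$ if $\partial_x-\mathbf U$ has a Green function bounded by $De^{-\lambda|x-y|}$. The one-sided limits of this Green function on the diagonal are $-\Pi$ and $\mathbb I-\Pi$. For a periodic Lax matrix, a dichotomy exists exactly when $z$ is outside the spectrum, and $\Pi$ is the projection defined above. The following lemma is standard.

\begin{lemma}\label{lem:rough}
Let $\mathbf U_0$ have a dichotomy $(D,\lambda)$, and let $\|\mathbf U-\mathbf U_0\|_\infty\le\lambda/(8D)$. Then $\mathbf U$ has a dichotomy $(2D,\lambda/2)$. Its projection depends holomorphically on $\mathbf U$, and $\|\Pi-\Pi_0\|_\infty\le8D^2\lambda^{-1}\|\mathbf U-\mathbf U_0\|_\infty$.
\end{lemma}
\begin{proof}
Expand the Green function in a Neumann series, and use $e^{-\lambda|\cdot|}*e^{-\lambda|\cdot|/2}\le4\lambda^{-1}e^{-\lambda|\cdot|/2}$.
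\end{proof}

The ratio $\Phi_2/\Phi_1$ solves the Riccati equation $m_x=2\ii zm-\psi^*-\psi m^2$. From now on $m$ denotes its truncated formal solution
\begin{equation}\label{m}
m(x;z)=\sum_{j=1}^{11}\frac{r_j}{(2\ii z)^j},\qquad r_1=\psi^*,\quad r_{j+1}=\partial_xr_j+\psi\sum_{i=1}^{j-1}r_ir_{j-i}.
\end{equation}

\begin{lemma}\label{lem:high}
There are absolute constants $C_0,C$ with the following property. Let $\psi$ be periodic with $\|\psi\|_{C^{11}}\le A$, where $A\ge2$. If $|z|\ge A^{C_0}$ and $\beta\ge|z|^{-7}/4$, then $\mathbf U$ has a dichotomy $(C,\beta/4)$, and
\[
\frac{\Phi_{+,2}}{\Phi_{+,1}}=m(x;z)+O(A^C|z|^{-4}),\qquad
\frac{\Phi_{-,1}}{\Phi_{-,2}}=-m(x;z^*)^*+O(A^C|z|^{-4}).
\]
In particular, $\|\Pi-\Pi^\dagger\|\le A^C(\beta|z|^{-2}+|z|^{-4})$.
\end{lemma}
\begin{proof}
Let $\mathbf S(x)\in SU(2)$ have first column $(1,m)^T/\sqrt{1+|m|^2}$, and put $\tilde{\mathbf U}=\mathbf S^\dagger\mathbf U\mathbf S-\mathbf S^\dagger\mathbf S_x$. The function $m$ solves the Riccati equation up to $O(A^C|z|^{-11})$, so $\tilde{\mathbf U}_{21}=O(A^C|z|^{-11})$. The Hermitian part of $\tilde{\mathbf U}$ is $\beta\mathbf S^\dagger\sigma_3\mathbf S$. Hence the upper triangular part of $\tilde{\mathbf U}$ is the sum of $\beta\sigma_3$, an imaginary diagonal matrix, and a term $O(A^C\beta/|z|)$.

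By Lemma \ref{lem:rough}, this triangular matrix has a dichotomy $(2,\beta/2)$. Its growing solution is parallel to $(1,0)^T$. Restoring the entry $\tilde{\mathbf U}_{21}$ changes the projection by $O(A^C|z|^{-11}/\beta)$, again by Lemma \ref{lem:rough}. This proves the dichotomy and the formula for $\Phi_+$.

The map $(\Phi_1,\Phi_2)\mapsto(-\Phi_2^*,\Phi_1^*)$ sends solutions at $z^*$ to solutions at $z$. Thus the same argument, with the second column of $\mathbf S$ parallel to $(-m(x;z^*)^*,1)^T$, gives the formula for $\Phi_-$. The last claim follows from $|m(x;z)-m(x;z^*)|\le A^C\beta|z|^{-2}$.
\end{proof}

\subsection{The background and the noise}
Let $\Sigma$ be the Lax spectrum of $u$ in the closed upper half-plane, and let $\cO=\C_+\setminus\Sigma$. Let $\gamma(z)$ be $\ell^{-1}$ times the logarithm of the spectral radius of the monodromy matrix of $u$ over one period $\ell$. The function $\gamma$ is continuous, is harmonic in $\cO$, vanishes exactly on $\Sigma$, and satisfies $0\le\gamma\le\beta$.

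Fix $R_0$ so large that Lemma \ref{lem:high} applies, for $|z|\ge R_0/2$, to every periodic function within distance $1$ of $u$ in $C^{11}$. Then
\[
\cG=\{z:\ |z|\ge R_0,\ \beta\ge|z|^{-7}\}\subset\cO .
\]
On $\cG$ we have $\beta-\gamma=\beta\av{1-n_+}=O(\beta|z|^{-2})$. Consequently
\begin{equation}\label{Sigma}
|\alpha|(\beta-\gamma)\le C\ \text{ in }\C_+,\qquad|\alpha|\beta\le C(1+|z|)^{-6}\ \text{ on }\Sigma .
\end{equation}

Put $\Gamma=L/\varepsilon$ and $\Lambda=\log\Gamma$. We call a quantity polynomially bounded if it is $O(\Gamma^C)$. Constants may depend on $u$ and $c$, but not on $L,\varepsilon,T$, and all statements below are for large $L$. By \eqref{regime} we can choose $\eta\to0$ with $\eta^2/(\varepsilon^2\Lambda)\to\infty$. Define
\[
\Omega=\{\|\varepsilon v\|_{C^{s-1}}\le\eta\},\qquad\A[Y]=\E\big[\av{Y}\,\big|\,\Omega\big].
\]
The derivatives of $v$ of order at most $s-1$ are stationary Gaussian processes with bounded variance, and their increments have variance $O(|x-y|)$. The Dudley and Borell inequalities \cite{AT} on unit intervals give
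\begin{equation}\label{bad}
\mathbb P(\Omega^c)\le CLe^{-\eta^2/(C\varepsilon^2)}=O(\Gamma^{-\kappa})\quad\text{for every }\kappa .
\end{equation}

The periodic problem is globally well-posed in $H^j$, $j\geq1$. Its classical conservation laws \cite{FT} and the Gagliardo-Nirenberg inequality give, uniformly in $L\ge1$,
\begin{equation}\label{apriori}
\sup_t\|\psi(t)\|_{H^j}\le C_j(1+\|\psi_0\|_{H^j})^{C_j},\qquad 1\le j\le s-1 .
\end{equation}
In particular $\sup_t\|\psi(t)\|_{C^{11}}\le L^C$ on $\Omega$.

Finally, let $z$ lie in a compact subset of $\cO$, and let the datum be within $2\eta$ of $u$ in the supremum norm. Lemma \ref{lem:rough} gives a dichotomy at $t=0$ with uniform constants, and $\Pi(x,0;z)$ is within $O(\eta)$ of the projection for $u$. By \eqref{growth},
\begin{equation}\label{spatial}
\log\frac{\|\Phi_\pm(y,0;z)\|}{\|\Phi_\pm(x,0;z)\|}=\pm\gamma(z)(y-x)+O(1+\eta|y-x|).
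\end{equation}

\section{The angle between the Bloch solutions}
The Lax operator is not self-adjoint, so the conservation of its spectrum does not keep $G$ bounded. The bound supplied by \eqref{Psi} is of order $T$ on average. In this section we reduce it to order $\Lambda$.

\begin{theorem}[The angle estimate]\label{thm:angle}
Let $S$ be a compact subset of $\cO$, or the set $\{R_0/2\le|z|\le\Gamma^{C_1},\ \beta\ge|z|^{-7}/4\}$ with $C_1$ fixed. For every $\kappa>0$ there is $C$ such that
\[
\E\big[1_\Omega\,(G(x,T;z)-C\Lambda)_+\big]\le\Gamma^{-\kappa}\qquad\text{for all }x\in\R,\ z\in S .
\]
\end{theorem}
\begin{proof}
Fix $x$ and $z$. Let $|z'-z|=\delta$, where $\delta$ is a large negative power of $\Gamma$. In the bounds $\Gamma^C$ below, the exponents do not depend on this power. Write \eqref{twofold} at $t=0$ as $\hat\psi_0=\psi_0+K(\psi_0,z')$.

We first estimate $K$. On $\Omega$, the matrix $\mathbf U$ at $t=0$ has a dichotomy with $D=O(1)$ and $\lambda^{-1}$ polynomially bounded. By Lemma \ref{lem:rough}, $\Pi$ is a bounded holomorphic function of $\mathbf U$ on a complex ball of radius $\Gamma^{-C}$ in $H^{s-1}$. The equation $\Pi_x=[\mathbf U,\Pi]$ shows that $\Pi$ is polynomially bounded in $H^s$ on this ball. By Cauchy's estimates, the first two derivatives of the map $H^{s-1}\ni\mathbf U\mapsto\Pi\in H^s$ are polynomially bounded on the ball of half the radius.

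The matrix $\mathbf U$ is real-affine in $(\psi_0,z)$, and $H^s$ is an algebra. The first denominator in \eqref{twofold} is at least $1$. The second equals $1$ at $z'=z$, and so is at least $1/2$ for $|z'-z|\le\delta$. Hence the first two derivatives of $K$ in $(\psi_0,z')$ are polynomially bounded. Since $K(\psi_0,z)=0$, we obtain on $\Omega$
\begin{equation}\label{K}
\|K\|_{H^s}+\|D_{\psi_0}K\|_{H^{s-1}\to H^s}\le\delta\,\Gamma^C .
\end{equation}

The data allowed by $\Omega$ form a convex set, so $K(\cdot,z')$ is Lipschitz on it. We extend it to $H^{s-1}$ by Kirszbraun's theorem and project its values onto a ball of $H^s$. This preserves both the bound and the Lipschitz constant. The Cameron-Martin norm of $\varepsilon v$ is equivalent to $\varepsilon^{-1}\|\cdot\|_{H^s}$, and the embedding of the Cameron-Martin space into $H^{s-1}$ has Hilbert-Schmidt norm $O(\varepsilon\sqrt L)$. Lemma \ref{lem:gauss} in Appendix A therefore gives
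\begin{equation}\label{TV}
\big|\E F(\psi_0+K(\psi_0,z'))-\E F(\psi_0)\big|\le\delta\,\Gamma^C\sup|F|
\end{equation}
for every bounded Borel function $F$.

We apply this to
\[
F(\psi_0)=\int_0^T(T-t)\,J[\psi](x,t)\,dt,
\]
truncated at a level $\Gamma^C$. By \eqref{apriori}, the level can be chosen so that on $\Omega$ neither $F(\psi_0)$ nor $F(\hat\psi_0)$ is affected. On $\Omega$, Proposition \ref{prop:two} gives
\[
F(\hat\psi_0)-F(\psi_0)=\log\tau(x,T)-\log\tau(x,0)-T\,\partial_t\log\tau(x,0).
\]
We normalize the seeds at the point $(x,0)$ by
\[
\|\Phi_+(z)\|=1,\qquad\det(\Phi_+(z),\Phi_-(z))=1,\qquad\Phi_-(z')=(\mathbb I-\Pi(z'))\Phi_-(z).
\]
For $z'=z$ we then have $\tau\equiv1$. By \eqref{growth}, $\partial_t\log\tau$ is a polynomial in $z,z',\psi$, their conjugates, and the entries of $\mathbf p,\mathbf p'$. The derivative bounds above thus show that $\log\tau(x,0)$ and $T\partial_t\log\tau(x,0)$ are $O(\delta\Gamma^C)$.

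We now average over the circle $|z'-z|=\delta$ and take expectations. From \eqref{gain} and \eqref{TV},
\[
2\,\E\Big[1_\Omega\Big(G(x,T;z)-\log\frac{3\beta}{\delta}\Big)_+\Big]\le\Gamma^C\big(\delta+\mathbb P(\Omega^c)\big).
\]
It remains to choose the power defining $\delta$ and to use \eqref{bad}.
\end{proof}

The energies will be read off at $z=\infty$, so we also need decay in $z$.

\begin{prop}\label{prop:decay}
For $z\in\cG$ we have $\A[G(\cdot,T;z)]\le C\Lambda^2T^{1/2}|z|^{-2}$.
\end{prop}
\begin{proof}
We work on $\Omega$ at a fixed point $(x,T)$. Put
\[
Y=T+\int_0^T|\psi(x,t)|\,dt,\qquad r_0=Y^{1/4},\qquad Z=\Lambda+\sup\{G(z):z\in\cG,\ |z|\le r_0\}.
\]
Consider the two curves $\beta=|z|^{-7}$, $|z|\ge r_0$. There \eqref{Psi} gives $\log\|\Psi\|\le4|z|^{-2}$, so $\Psi$ is within $O(|z|^{-2})$ of a unitary matrix. Since $\Pi(x,T)=\Psi\,\Pi(x,0)\Psi^{-1}$, Lemma \ref{lem:high} at time $0$ shows that $\|\Pi-\Pi^\dagger\|$ and $G$ are $O(|z|^{-2})$ on these curves at time $T$. Lemma \ref{lem:high} at time $T$ shows that both functions tend to zero as $z\to\infty$ in $\cG$.

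For $r\ge1$, the positive harmonic function $H_r=r(\beta+r)/|z+\ii r|^2$ satisfies
\[
\frac{r^2}{4|z|^2}\le H_r\le\frac r{|z|}\qquad\text{for }|z|\ge r .
\]
The maximum principle in $\cG\cap\{|z|>r_0\}$ gives $G\le CZH_{r_0}\le Cr_1/|z|$, where $r_1=Zr_0$. Hence $\|\Pi-\Pi^\dagger\|\le C$ on the arc $|z|=r_1$. The matrix $\Pi-\Pi^\dagger$ is harmonic in $z$, so its norm is subharmonic. A second use of the maximum principle gives $\|\Pi-\Pi^\dagger\|\le CH_{r_1}$ for $|z|\ge r_1$. By \eqref{G},
\[
G(z)\le Cr_1^2|z|^{-2}=CZ^2Y^{1/2}|z|^{-2}
\]
for $|z|\ge r_1$. The earlier bounds imply the same inequality on the rest of $\cG$.

By \eqref{Psi} and \eqref{apriori}, $Y$ and $Z$ are polynomially bounded. The subharmonic function $(G-C\Lambda)_+$ is bounded at $z\in\cG$ by its mean over the disc of radius $|z|^{-7}/2$ about $z$. Theorem \ref{thm:angle} therefore implies that for every $\kappa$ there is $C$ with $\A[(Z-C\Lambda)_+]\le\Gamma^{-\kappa}$. Conservation of mass gives $\A[Y]\le CT$. Thus $\A[Z^2Y^{1/2}]\le C\Lambda^2T^{1/2}$.
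\end{proof}

\section{Asymptotic analysis of the Bloch solutions}
In this section we determine the limit of the temporal growth rates
\[
g_\pm(x;z)=\frac1T\log\frac{\|\Phi_\pm(x,T;z)\|}{\|\Phi_\pm(x,0;z)\|},\qquad b_L(z)=\tfrac12\A[g_+-g_-].
\]
They are defined on $\cG$ and on any fixed compact subset of $\cO$. Put $N(z)=\A[G(\cdot,T;z)+G(\cdot,0;z)]$, and let $\Delta$ be the Laplacian in $z$. Each $\log\|\Phi_\pm\|$ is subharmonic, and the sum of their Laplacians is $\Delta G$. Hence
\begin{equation}\label{almost}
\big|\A[g_++g_-]\big|\le\frac NT,\qquad|\Delta b_L|\le\frac{\Delta N}{2T}.
\end{equation}
Section 4 and Lemma \ref{lem:high} show that
\begin{equation}\label{N}
N=O(\Lambda)\ \text{ on compact subsets of }\cO,\qquad N\le C\Lambda^2T^{1/2}|z|^{-2}\ \text{ on }\cG .
\end{equation}
The mean $\av{\partial_x\log\|\Phi_\pm\|}=\pm L^{-1}\log|\mu|$ does not depend on $t$. Thus \eqref{growth}, \eqref{psiw} and \eqref{spatial} give
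\begin{equation}\label{bL}
|b_L|\le C(1+|z|)\beta,\qquad\limsup|b_L(z)-4\alpha\gamma(z)|\le2M .
\end{equation}

To find the boundary values of the limit, we modify the datum far from $x$. Fix $A\ge1$ and $\chi\in C_c^\infty(0,\ell)$. Let $y_x$ be either the first multiple of $\ell$ to the right of $x+AT$, or the first one to the left of $x-AT-\ell$. Define
\[
\psi_0^\sharp(y)=\psi_0(y)+\theta\sum_{j\in\mathbb Z}\chi(y-y_x-jL),\qquad\theta=\Gamma^{-C_2}.
\]
Since $T=o(L)$, the two data agree on $[x-AT,x+AT]$. We mark quantities computed from $\psi_0^\sharp$ with $\sharp$. Suppose that $Y$ is a function of $x$ and of the datum that is polynomially bounded for data within $2\eta$ of $u$ in $C^{s-1}$. Lemma \ref{lem:gauss} with a constant map $K$, together with \eqref{bad}, gives
\begin{equation}\label{sharp}
\A[Y^\sharp]=\A[Y]+o(1)
\end{equation}
if $C_2$ is large compared with the exponent in that bound. We fix $C_2$ large enough for the two uses of \eqref{sharp} below.

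\begin{lemma}\label{lem:local}
For all $r,\delta>0$ there is $A$ such that, for every $\chi$ and every $z\in\C_+$ with $|z|\le r$,
\[
\limsup\frac1T\A\big[\log\|\Psi(z)\Psi^\sharp(z)^{-1}\|\big]\le\delta .
\]
\end{lemma}
\begin{proof}
Denote the expression under the $\limsup$ by $S(z)$. It is continuous and subharmonic. By \eqref{Psi}, it vanishes on $\R$ and grows at most linearly in each horizontal strip.

We estimate $S$ at $\alpha+\ii R$, where $R>\max(R_0,r)$. Write $\Psi=\mathbf C\mathbf X$. Here $\mathbf X$ transports solutions from $(x,0)$ to $(x+4\alpha T,0)$, and $\mathbf C$ transports them from there to $(x,T)$ along a straight segment. Both matrices have determinant one. By \eqref{growth},
\[
\log\|\mathbf X\|\le4|\alpha|RT,\qquad\log\|\mathbf C\|\le2RT\sup|\psi| .
\]
At $t=0$ the projection $\Pi$ is bounded, by Lemma \ref{lem:high}. Decomposing a vector along $\Phi_\pm$, we therefore also have
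\[
\log\|\mathbf C\|\le C+2R\sum_\pm\int_0^T|\psi w_\pm|\big(x+4\alpha(T-t),t\big)\,dt .
\]
By \eqref{psiw}, $\A[\log\|\mathbf C\|]\le(4M+o(1))T$ uniformly in $\alpha$. By \eqref{sharp}, the same holds for $\mathbf C^\sharp$. Moreover $\mathbf X=\mathbf X^\sharp$ when $|\alpha|\le A/4$. Hence
\[
S(\alpha+\ii R)\le8M+1+8|\alpha|R\,1_{\{|\alpha|>A/4\}} .
\]
In the strip $0<\beta<R$, the function $S$ is bounded by the Poisson integral of its boundary values. For $|z|\le r$ the constant term contributes at most $(8M+1)r/R$. The last term contributes an amount that tends to zero as $A\to\infty$, because the Poisson kernel of a strip decays exponentially. We choose first $R$ and then $A$.
\end{proof}

\begin{theorem}[The asymptotic growth rate]\label{thm:rate}
There is a unique bounded continuous function $h$ on $\overline{\C_+}$ that is harmonic in $\cO$ and equals $4\alpha\beta=\Im(2z^2)$ on $\Sigma$. It satisfies $h=O(1/|z|)$, and
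\[
b_L\longrightarrow b:=4\alpha\beta-h\qquad\text{in }L^1_{\rm loc}(\cO).
\]
\end{theorem}
\begin{proof}
Uniqueness follows from the maximum principle for bounded harmonic functions. So does the decay, since $|h|\le C(\beta+1)/|z+\ii|^2$ on $\Sigma$ by \eqref{Sigma}.

By \eqref{almost}--\eqref{bL}, the functions $b_L$ are locally bounded and $\Delta b_L\to0$ in $L^1_{\rm loc}(\cO)$. Thus every subsequence has a further subsequence converging in $L^1_{\rm loc}$ and almost everywhere to a harmonic function $b$. By \eqref{bL} and \eqref{Sigma}, $b-4\alpha\beta$ is bounded. It suffices to show that $b$ tends to zero at every finite boundary point of $\cO$.

Fix $r,\delta>0$, take $A$ from Lemma \ref{lem:local}, and let $z\in\cO$ with $|z|\le r$. Let $\Phi^u$ be the Bloch solution of $u$ at $z$ that decays at $+\infty$. Since $\Phi^u\ne0$, we can choose $\chi$ with
\[
\int_0^\ell\big(\chi^*(\Phi^u_1)^2+\chi(\Phi^u_2)^2\big)\,dy\ne0 .
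\]
Place the modification to the right of $x$. Let $\Phi$ and $\Phi^\sharp$ be the solutions $\Phi_-$ and $\Phi_-^\sharp$ at $t=0$, normalized to have length one at $x$. With $q=\psi_0^\sharp-\psi_0$, differentiating their Wronskian gives
\[
\det(\Phi,\Phi^\sharp)(x)=\int_x^\infty\big(q^*\Phi_1\Phi_1^\sharp+q\,\Phi_2\Phi_2^\sharp\big)\,dy .
\]
On $[y_x,y_x+\ell]$, each of $\Phi,\Phi^\sharp$ is a constant multiple of $\Phi^u(\cdot-y_x)+O(\eta)$. By \eqref{spatial}, both constants have modulus $e^{-A\gamma T+o(T)}$. The other copies of $\chi$ contribute an amount that is smaller by a factor $O(e^{-\gamma L})$. Since $\log\theta=o(T)$, we have, uniformly on $\Omega$ and in $x$,
\[
\log|\det(\Phi,\Phi^\sharp)(x)|\ge-2A\gamma T-o(T).
\]
On the other hand $\det\Psi=1$, so at the point $x$
\[
|\det(\Phi,\Phi^\sharp)|=|\det(\Psi\Phi,\Psi\Phi^\sharp)|\le e^{Tg_-}\,\|\Psi(\Psi^\sharp)^{-1}\|\,e^{Tg_-^\sharp}.
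\]
Take logarithms and apply $\A$. By \eqref{sharp} and Lemma \ref{lem:local},
\[
\liminf\A[g_-]\ge-A\gamma(z)-\delta/2 .
\]
Placing the modification to the left of $x$ gives the same bound for $g_+$. Since $\A[g_++g_-]\to0$, we conclude that
\[
|b(z)|\le A\gamma(z)+\delta/2\qquad\text{for }z\in\cO,\ |z|\le r .
\]
The constant $A$ does not depend on $z$, the function $\gamma$ is continuous and vanishes on $\Sigma$, and $\delta$ is arbitrary. Hence $b$ vanishes on the boundary. We extend it by zero on $\Sigma$ and put $h=4\alpha\beta-b$. By uniqueness, the whole sequence converges.
\end{proof}

The vanishing of $b$ on $\Sigma$ is the temporal dispersion relation of a soliton condensate supported on $\Sigma$, in the sense of \cite{ET,KT}. Theorem \ref{thm:rate} derives this relation from the Cauchy problem.

\section{The asymptotic values of the energies}
In this section we pass from the growth rate to the moments of the solution.

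\begin{theorem}[The asymptotic energies]\label{thm:main}
Let $u$ be a smooth periodic function, and let $\psi$ solve \eqref{NLS} with the datum \eqref{data}. Let $h$ be the function of Theorem \ref{thm:rate}. Then $W=\pi^{-1}\int_\cO|\nabla h|^2$ is finite, and in the limit \eqref{regime}
\[
\frac1T\int_0^T\E\av{|\psi|^4}\,dt\longrightarrow W-2\cE,\qquad
\frac1T\int_0^T\E\av{|\psi_x|^2}\,dt\longrightarrow W-\cE .
\]
\end{theorem}
\begin{proof}
By \eqref{bad}, \eqref{apriori} and the Cauchy-Schwarz inequality, the event $\Omega^c$ contributes $o(1)$. On $\Omega$, the conserved quantity $\av{|\psi_x|^2-|\psi|^4}$ equals $\cE+o(1)$. It therefore suffices to prove that
\[
W_L:=\frac1T\int_0^T\A\big[2|\psi_x|^2-|\psi|^4\big]\,dt\longrightarrow W .
\]
The proof has three steps. We find $W_L$ in the expansion of $b_L$ at very large $z$, transfer this information to bounded $z$, and identify the limit.

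Let $\omega$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\omega_r=\omega(|z|/r),\qquad\phi_r=\alpha\beta\,\omega_r,\qquad\cI_r(f)=\int_{\C_+}f\,\Delta\phi_r .
\]
The function $\Delta\phi_r$ is bounded uniformly in $r$ and supported in $r\le|z|\le2r$. Green's formula gives
\begin{equation}\label{I}
\cI_r(\Im z^{-1})=0,\qquad\cI_r(\Im z^{-2})=\pi .
\end{equation}
Let $\vartheta=1-\omega(\beta|z|^7)$, which cuts off a thin layer along the real axis, and let $f_L=b_L-4\alpha\beta$. In what follows $r\ge2R_0$.

\emph{Step 1.} For $z\in\cG$ with $|z|\ge L^C$, Lemma \ref{lem:high} applies at all times. We have
\[
\partial_t\log\Phi_{+,1}=-2\ii z^2+\ii|\psi|^2+(2z\psi+\ii\psi_x)\,\frac{\Phi_{+,2}}{\Phi_{+,1}} .
\]
Insert \eqref{m}, in which $r_2=\psi_x^*$ and $r_3=\psi_{xx}^*+\psi(\psi^*)^2$, and average in $x$. This gives
\[
\av{\partial_t\log|\Phi_{+,1}|}=\Im\Big(2z^2-\frac{\av{\Im(\psi^*\psi_x)}}z+\frac{\av{2|\psi_x|^2-|\psi|^4}}{4z^2}\Big)+O(L^C|z|^{-3}).
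\]
The formula for $\log|\Phi_{-,2}|$ has the opposite sign. Lemma \ref{lem:high} also shows that $\log(\|\Phi_+\|/|\Phi_{+,1}|)$ and $\log(\|\Phi_-\|/|\Phi_{-,2}|)$ differ by $O(L^C|z|^{-3})$. Hence
\[
f_L=\Im\Big(-\frac{P_L}z+\frac{W_L}{4z^2}\Big)+O(L^C|z|^{-3})
\]
with a real constant $P_L$. By \eqref{I}, there is a fixed $C_3$ such that
\begin{equation}\label{far}
\cI_\rho(\vartheta f_L)=\frac\pi4W_L+o(1)\qquad\text{for }L^{C_3}\le\rho\le2L^{C_3}.
\end{equation}

\emph{Step 2.} Put $\phi=\phi_{2r}-\phi_r$. Then
\[
\cI_{2r}(\vartheta f_L)-\cI_r(\vartheta f_L)=\int\vartheta\phi\,\Delta f_L-\int f_L\,(2\nabla\vartheta\cdot\nabla\phi+\phi\,\Delta\vartheta).
\]
The second integrand is supported in a layer where $\beta$ is comparable to $r^{-7}$, and this layer has area $O(r^{-6})$. There $f_L=O(r^{-6})$ by \eqref{bL}, and the bracket is $O(r^8)$. So the second integral is $O(r^{-4})$.

For the first integral, let $\tilde\omega=\omega_{4r}-\omega_{r/2}$. This function is nonnegative and equals $1$ on the support of $\phi$. Thus $|\vartheta\phi|\le Cr\,\vartheta\beta\tilde\omega$. Also $\int|\Delta(\vartheta\beta\tilde\omega)|\le Cr$. By \eqref{almost} and \eqref{N},
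\[
\Big|\int\vartheta\phi\,\Delta f_L\Big|\le\frac{Cr}T\int\vartheta\beta\tilde\omega\,\Delta N=\frac{Cr}T\int N\,\Delta(\vartheta\beta\tilde\omega)\le C\Lambda^2T^{-1/2}.
\]
We sum over the $O(\Lambda)$ dyadic scales between a fixed $r$ and $L^{C_3}$. Since $\Lambda^3T^{-1/2}\to0$, formula \eqref{far} yields
\[
\frac\pi4W_L=\cI_r(\vartheta f_L)+O(r^{-4})+o(1).
\]
By Theorem \ref{thm:rate}, $\cI_r(\vartheta f_L)\to\cI_r(-\vartheta h)=\cI_r(-h)+O(r^{-6})$. Therefore $W_L$ is bounded, and each of its limit points is within $O(r^{-4})$ of $\frac4\pi\cI_r(-h)$. It follows that both limits below exist and that
\begin{equation}\label{Wlim}
\lim W_L=\frac4\pi\lim_{r\to\infty}\cI_r(-h).
\end{equation}

\emph{Step 3.} Extended by zero outside $\cO$, the positive and negative parts of $b$ are continuous and subharmonic in the plane. Hence they belong to $H^1_{\rm loc}$, and $b\omega_r\in H^1_0(\cO)$. Since $h$ is harmonic in $\cO$, we have $\int\nabla h\cdot\nabla(b\omega_r)=0$. Now $4\phi_r=(h+b)\omega_r$ and $h=0$ on $\R$. The set $\Sigma$ is a locally finite union of analytic arcs and has zero area. Thus
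\[
4\,\cI_r(-h)=\int\nabla h\cdot\nabla(h\omega_r)=\int_\cO|\nabla h|^2\omega_r-\frac12\int_{\C_+}h^2\Delta\omega_r .
\]
The last term is $O(r^{-2})$, because $h=O(1/|z|)$. With \eqref{Wlim} and monotone convergence, this proves that $W<\infty$ and $W_L\to W$.
\end{proof}

\section{The asymptotic energies of plane and elliptic waves}
In this section we evaluate Theorem \ref{thm:main}. Let $\mathcal Q=W-2\cE$ and $\mathcal K=W-\cE$ be the limiting values of $\av{|\psi|^4}$ and $\av{|\psi_x|^2}$.

\subsection{The ratio of the energies}
\begin{cor}\label{cor:ratio}
For every smooth periodic $u$ we have $\mathcal Q\le2\mathcal K$. Equality holds if and only if $\Sigma\subset\R\cup\ii\R$, and then $\mathcal K=-\cE$ and $\mathcal Q=-2\cE$.
\end{cor}
\begin{proof}
We have $2\mathcal K-\mathcal Q=W\ge0$. If $W=0$, then $h$ is constant on each component of $\cO$. As $\cO$ is dense and $h$ is continuous and belongs to $H^1_{\rm loc}$, this forces $h\equiv0$, so $\alpha\beta=0$ on $\Sigma$. Conversely, if $\alpha\beta=0$ on $\Sigma$, then $h\equiv0$ by uniqueness.
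\end{proof}

For the plane wave $u=1$ we have $\Sigma=\R\cup\ii[0,1]$ and $\cE=-1$. Hence
\[
\frac1T\int_0^T\E\av{|\psi|^4}\,dt\longrightarrow2,\qquad\frac1T\int_0^T\E\av{|\psi_x|^2}\,dt\longrightarrow1 .
\]
This is the law found in \cite{AZ1}. In spectral terms, the noise changes the growth rate from $\Im(2z\sqrt{z^2+1})$ to $\Im(2z^2)$.

The Lax spectrum of the dnoidal wave $u=\mathrm{dn}(x,k)$, $0<k<1$, also lies in $\R\cup\ii\R$ \cite{BLOT,DS}. Hence $\mathcal Q=2\mathcal K$ for every $k$, which is the law found in \cite{AZ2}. To compute the value, we use
\[
u_{xx}=(2-k^2)u-2u^3,\qquad u_x^2=(2-k^2)u^2-u^4-(1-k^2).
\]
Multiplying the first equation by $u$ and averaging both, we obtain
\[
\mathcal Q=2\mathcal K=\frac23\Big((2-k^2)\frac{E(k)}{K(k)}+1-k^2\Big),
\]
where $K(k)$ and $E(k)$ are the complete elliptic integrals.

\subsection{The Gaussian value of the fourth moment}
A centered circular complex Gaussian field of intensity $M$ has fourth moment $2M^2$. This value is not special to the plane wave.

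\begin{cor}
If $\Sigma$ is connected and $\Sigma\setminus\R$ is bounded, then $\mathcal Q=2M^2$.
\end{cor}
\begin{proof}
By the maximum principle for $\gamma$, the set $\cO$ has no bounded component. It is therefore connected, and it is simply connected because $\Sigma$ is connected. Let $p$ be holomorphic in $\cO$ with $\Im p=\gamma$. By reflection, $p-z$ is analytic at infinity, and we normalize it to vanish there. Since $\gamma=\Re\av{-\ii z+u\,\Phi_{+,2}/\Phi_{+,1}}$, Lemma \ref{lem:high} gives
\[
p=z+\frac M{2z}-\frac{\av{\Im(u^*u_x)}}{4z^2}+\frac{\cE}{8z^3}+O(z^{-4}).
\]
The function $2\cos(\ell p)$ is the trace of the monodromy matrix, which is entire. So $p'$ has at most inverse square root singularities on the piecewise analytic boundary, and $p$ is bounded on bounded sets. It follows that $\Im p^2$ vanishes on the boundary, and $h=\Im(2z^2-2p^2)$. The coefficient of $z^{-2}$ in $2p^2$ is $(M^2+\cE)/2$. By \eqref{I} and \eqref{Wlim}, $W=2M^2+2\cE$, which proves the claim.
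\end{proof}

\begin{rmk}
Theorem \ref{thm:main} does not extend to all small perturbations. An Akhmediev breather of period $\ell>\pi$, taken at a very early time, is arbitrarily close to the plane wave. It returns to a plane wave at an exponential rate, so its time average of $\av{|\psi|^4}$ tends to $1$ rather than $2$.
\end{rmk}

\section{Conclusions}
We have determined the mean kinetic and potential energies produced by the noise-induced modulational instability of any smooth periodic wave of the focusing NLS equation. They depend on the wave only through its energy and the Dirichlet integral $W$ of its Lax spectrum. For plane and dnoidal waves they agree with the simulations of Agafontsev and Zakharov. The proof uses Darboux-B\"acklund transformations with Bloch seeds as approximate symmetries of the noise, and the Darboux determinant as a measure of the angle between the Bloch solutions.

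The theorem concerns averages over time and over the noise, for Gaussian noise with a power-law spectrum, in the regime \eqref{regime}. It does not give convergence at individual times. It also does not give the Rayleigh law for $|\psi|$ observed in \cite{AZ1}, which involves all the higher moments. These questions remain open, as does the limit $L\to\infty$ at fixed $\varepsilon$ and $T$ followed by $T\to\infty$.

\appendix
\section{Small transformations of Gaussian measures}
The following is a quantitative form of Ramer's change of variables \cite{R}.

\begin{lemma}\label{lem:gauss}
Let $X$ be a Gaussian vector in a separable real Hilbert space $\mathcal B$. Let $\mathcal H$ be its Cameron-Martin space, and let $\sigma$ be the Hilbert-Schmidt norm of the embedding $\mathcal H\to\mathcal B$. Suppose that $K:\mathcal B\to\mathcal H$ satisfies $\sup\|K\|_{\mathcal H}\le a$ and $\sigma\,\mathrm{Lip}(K)\le a$, where $a\le1/2$. Then every bounded Borel function $F$ satisfies
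\[
|\E F(X+K(X))-\E F(X)|\le2a\sup|F| .
\]
\end{lemma}
\begin{proof}
Write $X=\E X+\sum_iy_ie_i$, where $(e_i)$ is an orthonormal basis of $\mathcal H$ and the $y_i$ are independent standard Gaussian variables. Let $K_n$ be the projection of $K$ onto the span of $e_1,\dots,e_n$, and condition on $(y_i)_{i>n}$.

On $\R^n$, the derivative of $K_n$ has Hilbert-Schmidt norm at most $a$ almost everywhere. So $y\mapsto y+K_n(y)$ is a bi-Lipschitz bijection. By the change of variables formula and Gaussian integration by parts, the image of the standard Gaussian measure has relative entropy
\[
\E\Big[\tfrac12|K_n|^2+\tr DK_n-\log\det(\mathbb I+DK_n)\Big]\le\frac{a^2}2+\sum_{j\ge2}\frac{a^j}j\le\frac32a^2 .
\]
Pinsker's inequality gives the claim with $K_n$ in place of $K$. Letting $n\to\infty$ proves it for bounded continuous $F$, and these functions determine the total variation distance.
\end{proof}

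\end{document}
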